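# Dominating the James–Stein Estimator in Prediction Risk with Local Shrinkage

Claude

*Autonomous unpublished manuscript*

**Abstract.** In an orthogonal design, ridge regression with a data-driven tuning parameter is the positive-part James–Stein estimator. This estimator is inadmissible, but the known improvements on it are very small. Local shrinkage rules such as the horseshoe can be far better than it at some parameter values and are worse at others. We prove that this trade-off can be removed. For every $n\ge3$ and every estimator, there is a second estimator whose prediction risk is strictly below that of the positive-part James–Stein estimator at every mean vector $\theta$, and exceeds that of the first estimator by at most $C\sqrt n\log(n+\|\theta\|^2)$. This order is sharp. For the horseshoe regression we give an explicit rule whose excess is $n^{1/3}$ up to logarithmic factors. For subset selection the cost of domination is $O(\log n)$. Exact domination is therefore compatible with the sparse minimax rate $s\log(ep/s)$ under every design.

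## 1. Introduction

Consider the linear model
$$y=X\beta+\epsilon,\qquad \epsilon\sim\mathcal N(0,\sigma^2I_n),\tag{1}$$
where $X$ is a fixed $n\times p$ matrix of rank $n\ge3$ and $\sigma$ is known. We rescale so that $\sigma=1$. Write $\theta=X\beta$ for the mean and $\delta(y)=X\hat\beta$ for the fit. If $y^*$ is an independent copy of $y$, the prediction risk is
$$\mathbb E\|y^*-X\hat\beta\|^2=n+R(\theta,\delta),\qquad R(\theta,\delta)=\mathbb E_\theta\|\delta(y)-\theta\|^2.\tag{2}$$

Bhadra et al. (2016) asked when local shrinkage has smaller risk than tuned global shrinkage at finite $n$, in the manner of Stein (1956). They found an advantage for the horseshoe when a few coefficients are large and the rest vanish, and noted that there need be none in other configurations. A result in Stein's sense would hold at every parameter value. Can one keep the gains of local shrinkage while never doing worse than global shrinkage?

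Theorems 4.2 and 4.3 show that one can, and determine the price up to a constant factor. Theorems 5.1 and 6.1 give explicit estimators.

### 1.1 Connections with existing improvements on global shrinkage

The estimator of James and Stein (1961) dominates least squares and is dominated by its positive part (Baranchik, 1964). Kubokawa (1991) found an admissible improvement on the untruncated estimator. The positive part is not generalized Bayes, so it is inadmissible by Brown (1971). The first explicit improvement on it is due to Shao and Strawderman (1994).

These improvements are orthogonally equivariant, and within that class the James–Stein rule is optimal to first order (Stein, 1956; Beran, 1996). Its Bayes regret under centered isotropic Gaussian priors is also bounded uniformly in $n$ (Efron and Morris, 1973). The positive part is therefore commonly regarded as leaving little room for improvement. We know of no earlier estimator that dominates it and gains a fixed fraction of $n$ at some parameter value.

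### 1.2 Local shrinkage and combinations of estimators

Asymptotic optimality under sparsity is well developed for the horseshoe of Carvalho et al. (2010) and its relatives (van der Pas et al., 2017; Song, 2020; Zhai and Ročková, 2026). Nonparametric empirical Bayes rules approach the separable oracle of Robbins (1951); see Jiang and Zhang (2009). These results do not give domination at finite $n$. The multiple shrinkage estimators of George (1986) and the thresholding estimators of Zhou and Hwang (2005) do give exact domination, but over least squares.

Aggregation gives oracle inequalities for projections (Leung and Barron, 2006; Rigollet and Tsybakov, 2011) and for Lipschitz estimators (Bellec and Zhang, 2021). Arbitrary estimators can be combined after splitting the sample, which inflates their noise level (Nemirovski, 2000). All these inequalities have a positive remainder, so they do not imply domination of any candidate.

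### 1.3 Outline of main contributions

Our argument has two parts. Section 3 improves on the positive-part estimator by a margin that is only polynomially small in $n$ and $\|\theta\|$. We then combine estimators so that the loss against one favored candidate is smaller than this margin. The loss against the others depends only on the logarithm of the margin.

Section 4 treats arbitrary estimators, with no smoothness assumption and no sample splitting, and proves the matching lower bound. Section 5 treats the horseshoe and Section 6 treats subset selection. All proofs are in the appendix.

## 2. Global shrinkage regression as James–Stein estimation

Since $X$ has rank $n$, the mean $\theta$ ranges over $\mathbb R^n$, and every measurable $\delta$ is the fit of some $\hat\beta$. Throughout,
$$u=\|y\|^2,\qquad N=n+\|\theta\|^2.$$
The letters $C$ and $\kappa$ denote positive universal constants that may change from line to line.

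Fix $c\in[n-2,n]$. Our benchmark is
$$\delta_0(y)=\left(1-\frac cu\right)_+y.\tag{3}$$
The choice $c=n-2$ is the positive-part James–Stein estimator. The choice $c=n$ minimizes Stein's unbiased risk estimate over the tuning parameter of the g-prior, for any design. When all singular values of $X$ equal one, it also does so for ridge regression, which is the comparison made by Bhadra et al. (2016). We say that $\delta$ *strictly dominates* $\delta_0$ if $R(\theta,\delta)<R(\theta,\delta_0)$ for every $\theta\in\mathbb R^n$.

If $\delta$ is locally Lipschitz, and it and its derivative grow at most polynomially, then
$$\hat R[\delta]=n+\|\delta-y\|^2+2\operatorname{div}(\delta-y)$$
is unbiased for $R(\theta,\delta)$ (Stein, 1981). With $c'=2n-4-c$, we have $\hat R[\delta_0]=J(u)$, where
$$J(u)=\begin{cases}u-n,&u\le c,\\ n-cc'/u,&u>c.\end{cases}\tag{4}$$
The function $J$ jumps up by $4$ at $c$, and $|c'|\le c$. It follows from (4) that $R(\theta,\delta_0)\le n+1$, and that $R(\theta,\delta_0)\to n$ as $\|\theta\|\to\infty$.

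## 3. A polynomial margin over global shrinkage regression

Put $a=10/\sqrt c$ and $b=(n-c)/2\in[0,1]$. Define
$$f(u)=\left\{(1+a)^2(u-c)^2-4(1+a)u+2n+4\right\}e^{-a(u-c)/2},$$
$$g(u)=\frac{\mathbf 1\{u>c\}}{2u^b}\int_u^\infty\left\{(t-c)f(t)+\frac{\eta}{(n+t)^2}\right\}t^{b-1}\,dt,$$
where $\eta$ is the unique number that makes $g$ continuous at $c$.

**Theorem 3.1.** *There are universal constants $\kappa_1,\kappa_2>0$ such that*
$$\delta^\flat(y)=\delta_0(y)+\kappa_1n^{-3}\{f(u)+g(u)\}\,y$$
*satisfies, for all $n\ge3$, $c\in[n-2,n]$ and $\theta\in\mathbb R^n$,*
$$R(\theta,\delta^\flat)\le R(\theta,\delta_0)-\kappa_2N^{-2}.$$

See Appendix A.1 for the proof. The function $f$ has nonnegative mean under every noncentral $\chi^2_{n+2}$ law, but it is negative on average just beyond the threshold $c$. This creates a surplus, and $g$ spreads the surplus over all larger radii. The inadmissibility of $\delta_0$ is known. What we need from the theorem is the polynomial lower bound on the margin.

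## 4. Prediction risk for combinations of arbitrary estimators

In this section $\delta_1,\delta_2,\dots$ is any finite or countable family of estimators, with weights $w_j>0$ satisfying $\sum_jw_j\le1$. The estimators need only be measurable. They may be tuned from the data, discontinuous, or defined by non-convex optimization.

**Theorem 4.1.** *The following hold.*

*A. There is an estimator $\delta$ such that, for every $\theta$,*
$$R(\theta,\delta)\le\inf_j\left\{R(\theta,\delta_j)+\sqrt{2n}\,\left(1+\log\frac1{w_j}\right)\right\}.$$

*B. Let $\delta'$ be any estimator with finite risk, and let $\zeta\in(0,1]$. There is an estimator $\delta$ such that, for every $\theta$,*
$$R(\theta,\delta)\le R(\theta,\delta')+C\sqrt n\,\zeta N^{-3}\quad\text{and}\quad R(\theta,\delta)\le\inf_j\left\{R(\theta,\delta_j)+C\sqrt n\log\frac{N}{\zeta w_j}\right\}.$$

The proof, in Appendix A.2, reduces the problem to Bayes risks. The Bayes cost of not knowing which candidate is best equals a covariance with $\|\epsilon\|^2$, whose standard deviation is $\sqrt{2n}$. Taking $\delta'=\delta^\flat$ gives our main result.

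**Theorem 4.2** (Domination of global shrinkage). *For every $n\ge3$ there is an estimator $\delta$ that strictly dominates $\delta_0$ and satisfies, for every $\theta$,*
$$R(\theta,\delta)\le\inf_j\left\{R(\theta,\delta_j)+C\sqrt n\log\frac{n+\|\theta\|^2}{w_j}\right\}.$$
*It can be chosen admissible, and hence generalized Bayes.*

See Appendix A.3 for the proof. For a single candidate, and on a ball of radius $\varrho\ge\sqrt n$, the price of domination is thus at most $C\min\{n,\sqrt n\log\varrho\}$. This order cannot be lowered.

**Theorem 4.3** (Sharpness). *There are universal constants $n_0,C_0,\kappa>0$ with the following property. For $n\ge n_0$ and $\varrho^2\ge C_0n$, there is an estimator $\delta_1$ such that every $\delta$ with $R(\cdot,\delta)\le R(\cdot,\delta_0)$ satisfies*
$$\sup_{\|\theta\|\le\varrho}\{R(\theta,\delta)-R(\theta,\delta_1)\}\ge\kappa\min\{n,\sqrt n\log\varrho\}.$$

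The proof is in Appendix A.4.

The price is $o(n)$ on balls of polynomial radius, so any gain of order $n$ survives. In particular, the guarantees of Stein and of Robbins can be had together. Let $X=UDW^T$ be the singular value decomposition, and put $z=U^Ty$ and $\mu=U^T\theta$. The separable oracle risk is
$$R^*(\theta)=\inf_t\sum_{i=1}^n\mathbb E\{t(z_i)-\mu_i\}^2,$$
where the infimum is over all measurable $t:\mathbb R\to\mathbb R$.

**Corollary 4.1.** *There is a sequence of estimators $\delta^{(n)}$, each strictly dominating $\delta_0$, such that for every $B<\infty$,*
$$\limsup_{n\to\infty}\ \sup_{\|\mu\|_\infty\le B}\frac{R(\theta,\delta^{(n)})-R^*(\theta)}{n}\le0.$$

This is also proved in Appendix A.3.

## 5. A dominating version of the horseshoe regression

Theorem 4.2 asserts existence. For smooth candidates we can write the estimator down, and the price is smaller. Let
$$\Gamma(y)=\zeta_0(n+u)^{-3},$$
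where $\zeta_0\in(0,1]$ is the universal constant of Lemma A.5. Given candidates $\delta_1,\dots,\delta_M$ and positive functions $q_0,\dots,q_M$, define
$$\bar\delta=\frac{\sum_{j=0}^Mq_j\delta_j}{\sum_{j=0}^Mq_j},\qquad \delta^\star=\left(1-\frac1n\right)\bar\delta+\frac1n\,\delta^\flat.\tag{5}$$

Suppose that each candidate is continuously differentiable with bounded derivative, and that each $\hat R[\delta_j]$ is $\Lambda\sqrt n$-Lipschitz in $y$, with $\Lambda\ge1$. Put $t=(\Lambda^2n)^{1/3}$. If $t\le n$, use (5) with
$$q_0=\exp\left\{-\frac{J(u)-4\cdot\mathbf 1\{u>c\}}{t}\right\},\qquad q_j=\frac{w_j\Gamma}{n}\exp\left\{-25-\frac{\hat R[\delta_j]}{t}\right\}.$$
If $t>n$, set $\delta^\star=\delta^\flat$.

**Theorem 5.1.** *The estimator $\delta^\star$ strictly dominates $\delta_0$, and for every $\theta$,*
$$R(\theta,\delta^\star)\le\min_{1\le j\le M}\left\{R(\theta,\delta_j)+C(\Lambda^2n)^{1/3}\log\frac N{w_j}\right\}.$$

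See Appendix A.5 for the proof.

The horseshoe regression studied by Bhadra et al. (2016) gives the orthogonalized coefficients $\alpha=W^T\beta$ independent priors $\alpha_i\sim\mathcal N(0,\tau^2\lambda_i^2)$, with standard half-Cauchy $\lambda_i$. Let $\delta^{HS}_\tau$ be its posterior mean fit, and let $d_1,\dots,d_n$ be the singular values of $X$.

**Corollary 5.1** (The horseshoe regression). *Let $\mathcal T$ be a finite set of global scales, and put $L=1+\max_{\tau\in\mathcal T}\max_i|\log(\tau d_i)|$. The estimator $\delta^\star$ built from $\{\delta^{HS}_\tau:\tau\in\mathcal T\}$, with equal weights and $\Lambda=CL^{3/2}$, strictly dominates $\delta_0$. For every $\theta$,*
$$R(\theta,\delta^\star)\le\min_{\tau\in\mathcal T}R(\theta,\delta^{HS}_\tau)+CL\,n^{1/3}\log(|\mathcal T|N).$$

The proof is in Appendix A.6. After the singular value decomposition, this estimator requires $O(n|\mathcal T|)$ univariate integrals. Some modification of the horseshoe is necessary. With $D=I$ and fixed $\tau$, its risk at $\theta=0$ is proportional to $n$, whereas the risk of $\delta_0$ there is bounded.

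## 6. Risk comparisons with subset selection

For linear models the price falls to $\log n$ and no longer depends on the size of the signal. Let $V_1,\dots,V_M$ be subspaces of $\mathbb R^n$, with dimensions $s_j$, orthogonal projections $P_j$ and weights $w_j$ summing to at most one. Define
$$u_j=\|y-P_jy\|^2,\qquad \delta_j(y)=P_jy+\delta_0(y-P_jy),\qquad \ell(x)=\begin{cases}x,&x\le c,\\ c+c\log(x/c),&x>c.\end{cases}$$
For $n\ge100$, discard the subspaces with $s_j>n/8$ and use (5) with
$$q_0=e^{-\ell(u)/4},\qquad q_j=w_j\,\Gamma\,e^{-2s_j-\ell(u_j)/4}.$$
For $n<100$, set $\delta^\star=\delta^\flat$.

**Theorem 6.1.** *The estimator $\delta^\star$ strictly dominates $\delta_0$, and for every $\theta$,*
$$R(\theta,\delta^\star)\le\min_{1\le j\le M}\left\{\|\theta-P_j\theta\|^2+8s_j+4\log\frac1{w_j}\right\}+C\log n.$$

See Appendix A.7 for the proof. The form of the estimator follows the multiple shrinkage rules of George (1986), and the temperature $4$ is that of Leung and Barron (2006). Domination of $\delta_0$ comes from using the same threshold $c$ for every subspace, from the factor $\Gamma$, and from the correction $\delta^\flat$.

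Now take the spans of all subsets $S$ of the columns of $X$, with $w_S=2^{-|S|-1}\binom p{|S|}^{-1}$. Since $\binom ps\le(ep/s)^s$, we obtain the following.

**Corollary 6.1** (Sparse regression). *For every design, $\delta^\star$ strictly dominates $\delta_0$, and for every $\beta$,*
$$R(X\beta,\delta^\star)\le\min_{\beta'\in\mathbb R^p}\left\{\|X\beta'-X\beta\|^2+4\|\beta'\|_0\log\frac{p}{\|\beta'\|_0}+15\|\beta'\|_0\right\}+C\log n.$$
*In particular, simultaneously for all $1\le s\le p$,*
$$\sup_{\|\beta\|_0\le s}R(X\beta,\delta^\star)\le C\min\{s\log(ep/s),\,n\}.$$

The second statement uses $\log n\le\log p\le s\log(ep/s)$. The rate $s\log(ep/s)$ is minimax under sparse eigenvalue conditions (Raskutti et al., 2011).

For example, take $p=n$ and one large coefficient. The risk of $\delta_0$ is close to $n$, while that of $\delta^\star$ is $O(\log n)$. So the positive-part James–Stein estimator is dominated by an estimator whose risk $R$ is in places smaller by a factor of order $n/\log n$.

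## 7. Concluding remarks

Tuned global shrinkage can be improved at every parameter value while retaining, to first order, the gains of any competitor on balls of polynomial radius. The worst-case price is of order $\sqrt n\log n$ on such balls. It is smaller for the horseshoe, and logarithmic for subset selection.

The results have several limits. The constants are universal but large, and we make no numerical claims for moderate $n$. The admissible estimator in Theorem 4.2 is not explicit, and the estimator of Corollary 6.1 sums over exponentially many models. The noise variance is assumed known.

Finally, when the singular values are unequal, $\delta_0$ is the tuned g-prior regression and differs from tuned ridge regression. Theorem 4.1B then matches the risk of tuned ridge up to any prescribed inverse power of $n$. Exact domination would follow from an analogue of Theorem 3.1 for that estimator, which we leave open.

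## Appendix A. Proofs

We write $\rho=\|\theta\|$. The lemmas used below are collected in Appendix A.8.

### A.1 Proof of Theorem 3.1

Put $F=f+g$. For $\varepsilon>0$,
$$R(\theta,\delta_0+\varepsilon F(u)y)-R(\theta,\delta_0)=2\varepsilon\,\mathbb E[F(u)\,y\cdot(\delta_0-\theta)]+\varepsilon^2\,\mathbb E[uF(u)^2].\tag{A.1}$$
We use repeatedly that $c\ge1$ and $n/3\le c\le n$.

*The linear term for $f$.* Let $d=n+2$. The Poisson mixture representation of the noncentral chi-square law gives
$$\mathbb E[f(u)\,y\cdot\theta]=\rho^2\,\mathbb Ef(\chi^2_d(\rho^2)).$$
Write $f(u)=e^{-a(u-c)/2}Q((1+a)u)$, where $Q(x)=(x-x_0)^2-4x+2d$ and $x_0=(1+a)c$. Tilting a Gaussian vector by $e^{-a\|\cdot\|^2/2}$ shows that $\mathbb Ef(\chi^2_d(\rho^2))$ is a positive multiple of $\mathbb EQ(\chi^2_d(\nu))$, with $\nu=\rho^2/(1+a)$. The variable $\chi^2_d(\nu)$ has mean $d+\nu$ and variance $2d+4\nu$, so
$$\mathbb EQ(\chi_d^2(\nu))=(d+\nu-x_0)^2\ge0.$$
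Since $y\cdot\delta_0=(u-c)_+$, it follows that
$$\mathbb E[f(u)\,y\cdot(\delta_0-\theta)]\le\mathbb E[(u-c)_+f(u)].$$

*The linear term for $g$.* The function $g$ is Lipschitz and vanishes on $[0,c]$. By Stein's lemma,
$$\mathbb E[g(u)\,y\cdot(\delta_0-\theta)]=\mathbb E[g(u)\,y\cdot(y-\theta)-c\,g(u)]=\mathbb E[2b\,g(u)+2u\,g'(u)].$$
On $u>c$ the last integrand is $2u^{1-b}(u^bg)'=-(u-c)f(u)-\eta(n+u)^{-2}$. Adding the two terms gives
$$\mathbb E[F(u)\,y\cdot(\delta_0-\theta)]\le-\eta\,\mathbb E[(n+u)^{-2}\mathbf 1\{u>c\}].\tag{A.2}$$

*A lower bound on $\eta$.* By definition,
$$\eta=\frac{-\int_c^\infty(t-c)f(t)\,t^{b-1}dt}{\int_c^\infty(n+t)^{-2}t^{b-1}dt}.$$
The denominator lies between $c^{b-2}/32$ and $c^{b-2}$.

In the numerator put $x=t-c$, and consider the measure $xe^{-ax/2}(c+x)^{b-1}dx$ on $(0,\infty)$. Its mass is at least $\kappa c^b$, as one sees by integrating over $(0,\sqrt c)$. The factor $(c+x)^{b-1}$ is nonincreasing. Hence the mean of $x^2$ under the normalized measure is at most $24/a^2$, its value for the gamma law without that factor. The mean of the polynomial factor in $f$ is therefore at most
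$$24(1+1/a)^2-4(1+a)c+2c+8=32-35.2\sqrt c-1.76c\le-c.$$
Thus $\eta\ge\kappa n^3$. By Lemma A.1, the right side of (A.2) is at most $-\kappa n^3N^{-2}$.

*The quadratic term.* With $\xi=(u-c)/\sqrt c$, we have for all $u\ge0$
$$|f(u)|\le Cc(1+\xi^2)e^{-5\xi}.$$
For $u\ge c$ we have $1+\xi\ge u/c$, and so $(u-c)|f(u)|\le Cn^{7/2}u^{-2}$. This gives $\eta\le Cn^{7/2}$, and then $|g(u)|\le Cn^{7/2}u^{-2}$. By Lemma A.1,
$$\mathbb E[ug(u)^2]\le Cn^6\,\mathbb E(n+u)^{-2}\le Cn^6N^{-2}.$$

Next, $uf(u)^2\le Cn^3(e^{-5\xi}+e^{-15\xi})$. For $\lambda=5/\sqrt c$ or $\lambda=15/\sqrt c$,
$$\mathbb Ee^{-\lambda(u-c)}=e^{\lambda c}(1+2\lambda)^{-n/2}e^{-\lambda\rho^2/(1+2\lambda)}\le e^{n\lambda^2}e^{-\kappa\rho^2/\sqrt n}\le Cn^2N^{-2}.$$
Here we used $c\le n$ and $\log(1+2\lambda)\ge2\lambda-2\lambda^2$. Hence $\mathbb E[uF(u)^2]\le Cn^6N^{-2}$.

The right side of (A.1) is now at most $(-2\kappa\varepsilon n^3+C\varepsilon^2n^6)N^{-2}$. Take $\varepsilon=\kappa_1n^{-3}$ with $\kappa_1$ small. ∎

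### A.2 Proof of Theorem 4.1

Let $\theta$ have a finitely supported prior, and let the label $L$ be a function of $\theta$. Put $\omega_j(y)=\mathbb P(L=j\mid y)$, and
$$T=\frac{|\|\epsilon\|^2-n|}{\sqrt n},\qquad \xi=-\log\omega_L(y)\ge0.$$
The variable $T$ is independent of $(\theta,L)$, with $\mathbb ET^2=2$ and $\mathbb Ee^{T/8}\le C$.

Given $(y,L)$, the posterior mean is at least as good as $\delta_L$. By Lemma A.3, the Bayes risk $r$ therefore satisfies
$$r\le\mathbb ER(\theta,\delta_L)+\sqrt n\,\mathbb E[T\xi].\tag{A.3}$$

*Part A.* We have $\xi\le\log(1/w_L)+\xi'$, where $\xi'=\log_+(w_L/\omega_L)$. Since $\log_+^2x\le x$,
$$\mathbb E\xi'^2=\mathbb E\sum_j\omega_j\log_+^2(w_j/\omega_j)\le\sum_jw_j\le1.$$
So $\mathbb E[T\xi]\le\sqrt2\,\{1+\mathbb E\log(1/w_L)\}$. Choose $L(\theta)$ to attain the infimum in the claimed bound. It is attained because $w_j\to0$ for an infinite family. Then (A.3) verifies the hypothesis of Lemma A.2.

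*Part B.* Give $\delta'$ the label $0$, so that $\delta_L$ means $\delta'$ when $L=0$. Put $G(y)=\zeta(n+u)^{-3}\le1$. Lemma A.1 gives
$$\mathbb E_\theta G\le(\mathbb E_\theta G^2)^{1/2}\le C\zeta N^{-3},\qquad \{\mathbb E_\theta\log^2(1/G)\}^{1/2}\le C\log(N/\zeta).\tag{A.4}$$

On $\{L\ne0\}$ we have $\xi\le\log\{1/(w_LG)\}+\xi'$, now with $\xi'=\log_+(w_LG/\omega_L)$. As in Part A, $\mathbb E[\xi'^2;L\ne0]\le\mathbb EG$. Apply Cauchy–Schwarz conditionally on $\theta$ to the first term, and $T\xi'\le(T^2+\xi'^2)/2$ to the second. This gives
$$\mathbb E[T\xi;L\ne0]\le C\,\mathbb E\left[\log\frac N{\zeta w_L};L\ne0\right]+C\zeta\,\mathbb EN^{-3}.$$

On $\{L=0\}$ put $\lambda(y)=16\log(1/G)$. Then
$$T\xi\le\lambda\xi+\tfrac12\xi^2+\tfrac12(T-\lambda)_+^2.$$
For $0<x\le1$, both $x\log(1/x)$ and $x\log^2x$ are at most $1-x$. Conditioning on $y$,
$$\mathbb E[\lambda\xi+\tfrac12\xi^2;L=0]\le\mathbb E[(\lambda+\tfrac12)(1-\omega_0)]=\mathbb E[\lambda+\tfrac12;L\ne0]\le C\,\mathbb E[\log(N/\zeta);L\ne0].$$
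Also $(T-\lambda)_+^2\le Ce^{(T-\lambda)/16}=Ce^{T/16}G$. By Cauchy–Schwarz and (A.4), its expectation given $\theta$ is at most $C\zeta N^{-3}$.

Altogether, for a universal $C_1$,
$$\mathbb E[T\xi]\le C_1\mathbb E\left[\log\frac N{\zeta w_L};L\ne0\right]+C_1\zeta\,\mathbb EN^{-3}.$$
Define
$$h(\theta)=C_1\sqrt n\,\zeta N^{-3}+\min\left[R(\theta,\delta'),\ \min_{j\ge1}\left\{R(\theta,\delta_j)+C_1\sqrt n\log\frac N{\zeta w_j}\right\}\right],$$
and let $L(\theta)$ attain the minimum. By (A.3), $r\le\mathbb Eh(\theta)$ for every finitely supported prior. Lemma A.2 gives an estimator with risk at most $h$, which implies both claims. ∎

### A.3 Proofs of Theorem 4.2 and Corollary 4.1

Apply Theorem 4.1B with $\delta'=\delta^\flat$. Since $\sqrt n\le N$, a sufficiently small universal $\zeta$ makes the first remainder at most $\kappa_2N^{-2}/2$. Theorem 3.1 then gives strict domination, and the second bound of Theorem 4.1B is the asserted inequality.

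For admissibility, consider all estimators whose risk is everywhere at most that of this $\delta$. By the proof of Lemma A.2, they form a weakly compact convex subset of $L^2(\mathbb P_0)$. On this set the average risk under a standard Gaussian prior is finite, convex and lower semicontinuous, so it has a minimizer. If another estimator dominated the minimizer, their midpoint would have strictly smaller risk at every $\theta$, a contradiction. Finally, admissible estimators of a normal mean under quadratic loss are generalized Bayes (Brown, 1971). ∎

For the corollary, enumerate as $t_1,t_2,\dots$ the compactly supported, continuous, piecewise linear functions with rational nodes and values. For a law $H$ on $[-B,B]$, let $r(t,H)$ be the average risk of $t$ in the univariate normal means problem, and let $r^*(H)$ be the Bayes risk.

The $t_j$ are dense in $L^2$ of the marginal law, so $\inf_jr(t_j,H)=r^*(H)$. The functions $r(t_j,\cdot)$ and $r^*$ are weakly continuous, by dominated convergence. Dini's theorem then shows that $\min_{j\le k}r(t_j,H)\to r^*(H)$ uniformly in $H$ as $k\to\infty$.

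Apply Theorem 4.2 to the rules that apply $t_j$ to each coordinate of $z$, with $w_j=2^{-j}$. If $H$ is the empirical law of $\mu$, these rules have risk $n\,r(t_j,H)$, and $R^*(\theta)=n\,r^*(H)$. Since $N\le n(1+B^2)$, the remainder is $o(n)$ for $j\le k$. Let $n\to\infty$ and then $k\to\infty$. ∎

### A.4 Proof of Theorem 4.3

The proof combines a change of measure, as in the constrained risk inequality of Brown and Low (1996), with a random code at channel capacity. The $\sqrt n$ fluctuation of the information density is the channel dispersion of Polyanskiy et al. (2010).

Put $v=\varrho/\sqrt{C_0n}\ge1$. The prior $\mathcal N(0,vI)$ has marginal density $m_0$, that of $\mathcal N(0,(1+v)I)$, and Bayes rule $\delta_G=vy/(1+v)$. If $R(\cdot,\delta)\le R(\cdot,\delta_0)$, comparison of Bayes risks gives
$$\int\|\delta-\delta_G\|^2m_0\le\int\|\delta_0-\delta_G\|^2m_0\le\int u\left(\frac cu-\frac1{1+v}\right)^2m_0=\frac{2+(c-n+2)^2/(n-2)}{1+v}\le\frac6v.\tag{A.5}$$

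Let $M=\lceil(1+v)^{n/2}\rceil$, and draw $\theta_1,\dots,\theta_M$ independently from $\mathcal N(0,vI)$. Let $m_1$ and $\delta_1$ be the marginal density and Bayes rule for the uniform prior on these points. With $\phi$ the standard Gaussian density, put
$$A_j(y)=\frac{\phi(y-\theta_j)}{Mm_0(y)},$$
so that $m_1/m_0=\sum_jA_j$. Define
$$\Delta=\min\{\sqrt n,\tfrac14\log(nv)\},\qquad \mathcal B=\{y:\ m_1\le2e^\Delta m_0,\ \|\delta_1-\delta_G\|^2\ge n/9\}.$$

We claim that $\mathbb E\int_{\mathcal B}m_1\ge\kappa\Delta/\sqrt n$ for large $n$, where the expectation is over the points. By symmetry this expectation is $\mathbb P(y\in\mathcal B)$ with $y=\theta_1+\epsilon$. Up to an error in $[-\log2,0]$, $\log A_1$ equals
$$\frac12\sum_{i=1}^n\left(\frac{y_i^2}{1+v}-\epsilon_i^2\right).$$
The summands, including the factor $1/2$, are independent and centered. They have variance $v/(1+v)\in[1/2,1]$ and uniformly bounded third absolute moments. Since $\frac14\log n\le\Delta\le\sqrt n$, the Berry–Esseen theorem gives
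$$\mathbb P(64\le A_1\le e^\Delta)\ge\frac{\kappa(\Delta-\log128)-C}{\sqrt n}\ge\frac{\kappa\Delta}{2\sqrt n}.$$
Also $\|\theta_1-\delta_G(y)\|^2$ is distributed as $\{v/(1+v)\}\chi_n^2$. It is therefore at least $n/4$, except with probability $e^{-\kappa n}$.

Conditionally on $(\theta_1,y)$, the sums
$$\sum_{j\ge2}A_j\qquad\text{and}\qquad\sum_{j\ge2}A_j\|\theta_j-\delta_G(y)\|$$
have expectations at most $1$ and $\sqrt n$. With conditional probability at least $1/2$, they are at most $4$ and $4\sqrt n$. When all these events occur, $m_1/m_0\le2e^\Delta$ and
$$\|\delta_1-\delta_G\|\ge\frac{A_1\sqrt n/2-4\sqrt n}{A_1+4}\ge\frac{\sqrt n}3.$$
This proves the claim.

A union bound gives $\max_j\|\theta_j\|^2\le Cnv\log(2+v)$ except with probability $e^{-n}$. This quantity is at most $\varrho^2=C_0nv^2$ if $C_0$ is large. We may therefore fix the points so that they all lie in the ball and $\int_{\mathcal B}m_1\ge\kappa\Delta/\sqrt n$. Then, by (A.5),
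$$\begin{aligned}\frac1M\sum_j\{R(\theta_j,\delta)-R(\theta_j,\delta_1)\}&=\int\|\delta-\delta_1\|^2m_1\\&\ge\int_{\mathcal B}\left(\tfrac12\|\delta_1-\delta_G\|^2-\|\delta-\delta_G\|^2\right)m_1\\&\ge\frac{\kappa\sqrt n\,\Delta}{18}-\frac{12e^\Delta}{v}.\end{aligned}$$
Finally, $e^\Delta/v\le n^{1/4}$, and $nv\ge\varrho$ for $n\ge C_0$. ∎

### A.5 Proof of Theorem 5.1

If $t>n$, the result follows from Theorem 3.1 and $R(\theta,\delta^\flat)\le n+1$. Suppose $t\le n$. Put
$$e_0=J(u)-4\cdot\mathbf 1\{u>c\},\qquad e_j=\hat R[\delta_j]+25t\quad(j\ge1).$$
By (4), $e_0$ is $2\sqrt n$-Lipschitz in $y$. Also $\|\nabla\log\Gamma\|\le3/\sqrt n$. Hence
$$\|\nabla\log q_j-\nabla\log q_0\|\le\frac{3\Lambda\sqrt n}t+\frac3{\sqrt n}\le5\sqrt t.$$

Let $\omega_j=q_j/\sum_kq_k$. Since $\sum_j\omega_j(\delta_j-\bar\delta)=0$, we may subtract $\nabla\log q_0$ from each gradient in Lemma A.4A. Completing the square then gives
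$$\hat R[\bar\delta]\le\omega_0J(u)+\sum_{j\ge1}\omega_je_j.\tag{A.6}$$
Now $J(u)\ge e_0$, $\omega_j\le q_j/q_0$, and $xe^{-x/t}\le t\le n$. Therefore
$$\hat R[\bar\delta]-J(u)\le\sum_{j\ge1}\frac{w_j\Gamma}n\,(e_j-e_0)_+\,e^{-(e_j-e_0)/t}\le\Gamma.$$
Lemma A.5 gives strict domination.

For the risk bound, apply Lemma A.4B to (A.6) with $\nu_0=1$ and $\nu_j=w_j\Gamma/n$. For each $k\ge1$,
$$\hat R[\bar\delta]\le4+\hat R[\delta_k]+25t+t\log\frac{2n}{w_k\Gamma}.$$
Take expectations and use Lemmas A.1 and A.5. ∎

### A.6 Proof of Corollary 5.1

In the coordinates $z=U^Ty$, the horseshoe fit acts separately on each coordinate. Fix one coordinate, call it $z$, and put $\vartheta=(\tau d_i)^{-2}$. As in Bhadra et al. (2016), the change of variable $Z=(1+\tau^2d_i^2\lambda_i^2)^{-1}$ gives the marginal density
$$m(z)\propto\int_0^1e^{-xz^2/2}(1-x)^{-1/2}\{\vartheta+(1-\vartheta)x\}^{-1}dx.$$
The posterior density of $Z$ is proportional to the integrand, and the fit is $z+h(z)$ with $h=(\log m)'$. With moments taken under this posterior,
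$$h=-z\,\mathbb EZ,\qquad h'=-\mathbb EZ+z^2\operatorname{Var}Z,\qquad h''=3z\operatorname{Var}Z-z^3\,\mathbb E(Z-\mathbb EZ)^3.$$
Put $Y=z^2Z$. Since $|z|Z\le Y^{1/2}$,
$$|h|\le\mathbb EY^{1/2},\qquad|h'|\le1+\mathbb EY,\qquad|h''|\le3\,\mathbb EY^{1/2}+8\,\mathbb EY^{3/2}.$$

The factor $\{\vartheta+(1-\vartheta)x\}^{-1}$ lies between $1$ and $1/\vartheta$. For $r\ge0$, the integral $\int_0^1e^{-rx}(1-x)^{-1/2}dx$ is within constant factors of $1/(1+r)$. Hence
$$\mathbb Ee^{Y/4}=\frac{m(z/\sqrt2)}{m(z)}\le C\max(\vartheta,1/\vartheta),$$
and so $\mathbb EY^k\le CL^k$ for $0\le k\le3/2$.

Thus $h'$ is bounded. The contribution of this coordinate to $\hat R$ is $1+h^2+2h'$, whose derivative is at most $CL^{3/2}$ in absolute value. So $\hat R[\delta_\tau^{HS}]$ is $CL^{3/2}\sqrt n$-Lipschitz, and Theorem 5.1 applies. ∎

### A.7 Proof of Theorem 6.1

Once domination is proved, we have $R(\theta,\delta^\star)\le n+1$. This covers the risk bound for $n<100$ and for the discarded subspaces. Assume $n\ge100$ and $s_j\le n/8$, and put $u_0=u$, $s_0=0$ and $\omega_j=q_j/\sum_kq_k$.

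*The unbiased risk estimate.* We have $\delta_j=y-\frac12\nabla\{\ell(u_j)\}$, and direct differentiation gives
$$\hat R[\delta_j]=J(u_j)+2s_j\ell'(u_j).$$
Moreover,
$$\nabla\log q_j=\tfrac12(\delta_j-y)+\mathbf 1\{j\ge1\}\nabla\log\Gamma.$$
In Lemma A.4A, the first part of this gradient cancels the variance term. The second part contributes
$$2\omega_0\,\nabla\log\Gamma\cdot(\bar\delta-\delta_0)=-\frac{12\,\omega_0}{n+u}\,y\cdot(\bar\delta-\delta_0).$$
This is nonpositive, because $u_j\le u$ and $y\cdot(\delta_j-\delta_0)=\min(u,c)-\min(u_j,c)$. Thus
$$\hat R[\bar\delta]\le\sum_{j\ge0}\omega_j\hat R[\delta_j].\tag{A.7}$$

*Domination.* Put $\Delta_j=\ell(u)-\ell(u_j)\ge0$. Away from its upward jump, $J'\ge(c'/c)\,\ell'^2$. Also $\ell'=\exp\{-(\ell-c)_+/c\}$, so for $x\ge u_j$,
$$\ell'(x)\ge\ell'(u_j)\,e^{-\{\ell(x)-\ell(u_j)\}/c}.$$
Integrating from $u_j$ to $u$ gives
$$J(u)-J(u_j)\ge c'\,\ell'(u_j)\,(1-e^{-\Delta_j/c}).$$

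Suppose $\hat R[\delta_j]>J(u)$. Then $1-e^{-\Delta_j/c}<2s_j/c'$. Since $2s_j/c'\le25/96$ and $c/c'\le100/96$, this forces $\Delta_j\le3s_j$. In all cases $\hat R[\delta_j]-J(u)\le2s_j$. Using $\omega_j\le q_j/q_0=w_j\Gamma e^{-2s_j+\Delta_j/4}$ in (A.7), we get
$$\hat R[\bar\delta]-J(u)\le\Gamma\sum_{j\ge1}w_j\,2s_je^{-5s_j/4}\le\Gamma.$$
Lemma A.5 gives strict domination.

*The risk bound.* Define
$$e_0=\ell(u)+4\log\Gamma,\qquad\nu_0=1,\qquad e_j=\ell(u_j)+2s_j,\qquad\nu_j=w_je^{-3s_j/2}\quad(j\ge1).$$
Then $\omega_j\propto\nu_je^{-e_j/4}$. We claim that for all $j\ge0$,
$$\hat R[\delta_j]\le e_j-n+C\log n.\tag{A.8}$$

For $x\le c$ we have $J(x)=\ell(x)-n$. For $x>c$, formula (4) and $c'\le c$ give
$$\ell(x)-n+4-J(x)\ge c\left\{\log\frac xc-1+\frac cx\right\}\ge\max\left\{0,\ 12\log\frac xc-12\right\}.$$
Nonnegativity gives (A.8) for $j\ge1$. The second lower bound gives it for $j=0$, because $-4\log\Gamma\le C\log n+12\log_+(u/c)$.

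Combine (A.7), (A.8) and Lemma A.4B with $t=4$. Since $\ell(x)\le x$, for each $k\ge1$,
$$\hat R[\bar\delta]\le u_k+8s_k-n+4\log(1/w_k)+C\log n.$$
Finally, $\mathbb Eu_k=\|\theta-P_k\theta\|^2+n-s_k$. Take expectations and apply Lemma A.5. ∎

### A.8 Technical lemmas

**Lemma A.1.** *For $0<k\le6$,*
$$\mathbb E_\theta(n+u)^{-k}\le CN^{-k},\qquad\mathbb E_\theta\log^2(n+u)\le\log^2(2N),\qquad\mathbb E_\theta[(n+u)^{-2}\mathbf 1\{u>c\}]\ge\kappa N^{-2}.$$

*Proof.* Projecting $y$ on the direction of $\theta$ gives $\mathbb P(u\le\rho^2/4)\le e^{-\rho^2/8}$. The first expectation is thus at most $(n+\rho^2/4)^{-k}+n^{-k}e^{-\rho^2/8}\le CN^{-k}$.

The second bound is Jensen's inequality, since $\log^2$ is concave on $[3,\infty)$ and $\mathbb Eu=N$.

For the third, $\mathbb P(u>c)\ge\mathbb P(\chi_n^2>n)\ge\kappa_0$ for a universal $\kappa_0>0$, while $\mathbb P(u>2N/\kappa_0)\le\kappa_0/2$. ∎

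The next lemma is a form of the minimax theorem of Wald (1950).

**Lemma A.2.** *Let $h:\mathbb R^n\to[0,\infty]$. Suppose that every prior $\pi$ with finite support in $\{h<\infty\}$ has Bayes risk at most $\int h\,d\pi$. Then some estimator satisfies $R(\theta,\delta)\le h(\theta)$ for every $\theta$.*

*Proof.* Let $\Theta_0\subset\{h<\infty\}$ be finite and let $\varepsilon>0$. The vectors in $\mathbb R^{\Theta_0}$ that lie above the risk vector of some estimator form a convex set. If this set missed $\{x:x_\theta<h(\theta)+\varepsilon\text{ for all }\theta\in\Theta_0\}$, a separating hyperplane would give a prior with Bayes risk at least $\int h\,d\pi+\varepsilon$. So some estimator has risk below $h+\varepsilon$ on $\Theta_0$.

We may assume $h(\theta_0)<\infty$ for some $\theta_0$. The sets $\{\delta\in L^2(\mathbb P_{\theta_0}):R(\theta,\delta)\le h(\theta)+\varepsilon\}$ are convex. They are closed by Fatou's lemma, and hence weakly closed. Those with $\theta=\theta_0$ are bounded, and hence weakly compact. The family, indexed by $\theta$ and $\varepsilon$, has the finite intersection property, so its intersection is nonempty. ∎

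The following identity is a form of de Bruijn's identity, closely related to the I-MMSE formula of Guo et al. (2005).

**Lemma A.3.** *Let $\theta$ have a finitely supported prior, let $L$ be a function of $\theta$, and put $\omega_j(y)=\mathbb P(L=j\mid y)$. Then*
$$\mathbb E\|\theta-\mathbb E(\theta\mid y)\|^2=\mathbb E\|\theta-\mathbb E(\theta\mid y,L)\|^2-\mathbb E[(\|\epsilon\|^2-n)\log\omega_L(y)].$$

*Proof.* Tweedie's formula gives $\mathbb E(\theta\mid y,L=j)-\mathbb E(\theta\mid y)=\nabla\log\omega_j$. The difference between the two risks is therefore $\mathbb E\|\nabla\log\omega_L\|^2$.

The first two derivatives of $\log\omega_j$ are bounded. Writing $\nabla^2$ for the Laplacian and integrating by parts twice,
$$\mathbb E[(\|\epsilon\|^2-n)\log\omega_L]=\mathbb E\,\nabla^2\log\omega_L=\mathbb E\sum_j\nabla^2\omega_j-\mathbb E\|\nabla\log\omega_L\|^2.$$
The sum vanishes because $\sum_j\omega_j=1$. ∎

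The two computations in the next lemma are used by Leung and Barron (2006).

**Lemma A.4.** *Let $\delta_j$ and $q_j>0$, $0\le j\le M$, be locally Lipschitz. Put $\omega_j=q_j/\sum_kq_k$ and $\bar\delta=\sum_j\omega_j\delta_j$.*

*A. Almost everywhere,*
$$\hat R[\bar\delta]=\sum_j\omega_j\hat R[\delta_j]-\sum_j\omega_j\|\delta_j-\bar\delta\|^2+2\sum_j\omega_j\nabla\log q_j\cdot(\delta_j-\bar\delta).$$

*B. If $\omega_j\propto\nu_je^{-e_j/t}$ with $t>0$, $\nu_j>0$ and $\sum_j\nu_j\le2$, then $\sum_j\omega_je_j\le e_k+t\log(2/\nu_k)$ for every $k$.*

*Proof.* Part A follows from the variance decomposition of $\|\bar\delta-y\|^2$ and the formula $\nabla\omega_j=\omega_j(\nabla\log q_j-\sum_k\omega_k\nabla\log q_k)$. For Part B, write
$$\sum_j\omega_je_j=-t\log\sum_j\nu_je^{-e_j/t}+t\sum_j\omega_j\log(\nu_j/\omega_j).$$
Keep only the $k$th term in the first sum, and apply Jensen's inequality to the second. ∎

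**Lemma A.5.** *There is a universal $\zeta_0\in(0,1]$ with the following property. Let $\Gamma=\zeta_0(n+u)^{-3}$, and suppose that $R(\theta,\bar\delta)\le R(\theta,\delta_0)+\mathbb E_\theta\Gamma$ for all $\theta$. Then $\delta^\star=(1-1/n)\bar\delta+\delta^\flat/n$ strictly dominates $\delta_0$, and $R(\theta,\delta^\star)\le R(\theta,\bar\delta)+2$.*

*Proof.* Convexity of the loss, Theorem 3.1 and Lemma A.1 give
$$R(\theta,\delta^\star)\le R(\theta,\delta_0)+\frac{C\zeta_0}{N^3}-\frac{\kappa_2}{nN^2}.$$
Since $N\ge n$, it suffices to take $C\zeta_0<\kappa_2$. The second claim follows from convexity and $R(\theta,\delta^\flat)\le n+1$. ∎
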